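# Components of spaces of representations and Langlands duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the moduli spaces of representations of a closed surface group in the real forms of a complex semisimple group $G$. We prove that their connected components satisfy Langlands duality. The components fall into packets, each of which is a set of Galois orbits in a finite abelian group, and passing to the dual group $G^\vee$ replaces that finite group by its Pontryagin dual. In general the packets also contain components of maximal representations in certain subgroups. For split groups no such terms occur, so the moduli spaces for $G(\mathbb R)$ and $G^\vee(\mathbb R)$ have the same number of components. The results hold in genus $g\ge3$, and in genus $2$ when $G$ has no factor of type $A_1$ or $A_2$. The main step identifies components with certain points of the Higgs moduli stack over a field of Laurent series.

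## 1. Introduction

Let $\Sigma$ be a closed Riemann surface of genus $g\geq 2$. For a real reductive group $H$, write
$$\mathcal M_H=\operatorname{Hom}(\pi_1\Sigma,H)^+/H$$
for the moduli space of reductive representations. Its components were counted by Goldman [Gol] for $\mathrm{SL}(2,\mathbb R)$ and by Hitchin [Hi] for $\mathrm{PSL}(r,\mathbb R)$. Gothen [Go] found that the representations in $\mathrm{Sp}(4,\mathbb R)$ of maximal Toledo invariant form $3\cdot2^{2g}+2g-4$ components, and García-Prada and Mundet [GM] completed the count for that group. Later work treats $\mathrm U(p,q)$ [BGG], the maximal and zero Toledo invariants for $\mathrm{Sp}(2r,\mathbb R)$ [GGM2], and $\mathrm{SO}(p,q)$ [Co, A+]. The known components that characteristic classes fail to detect are constructed uniformly in [B+].

In this paper we prove a relation between the answers for different groups. Let $G$ be a connected complex semisimple group and $G^\vee$ its Langlands dual. We assume throughout that

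$(*)$ either $g\ge3$, or $g=2$ and $G$ has no simple factor of type $A_1$ or $A_2$.

**Theorem A.** *Let $G(\mathbb R)$ and $G^\vee(\mathbb R)$ be the groups of real points of the split forms. Then $\mathcal M_{G(\mathbb R)}$ and $\mathcal M_{G^\vee(\mathbb R)}$ have the same number of connected components.*

The two counts can arise in quite different ways. For $r\ge3$ the space $\mathcal M_{\mathrm{SO}(r,r+1)}$ has $6\cdot 2^{2g}+2r(g-1)-1$ components [A+]. The term $2r(g-1)-1$ counts Collier's generalizations of Gothen's exceptional components. For the dual group $\mathrm{Sp}(2r,\mathbb R)$, the same term counts the non-maximal values of the Toledo invariant. It follows that each such value gives a connected space (Corollary 5.3).

To treat all real forms, fix a pinned automorphism $\theta$ of $G$ with $\theta^2=1$, that is, an inner class of real forms. Put $\widehat G=G\rtimes\{1,\theta\}$, and let $\tau$ be a compact conjugation commuting with $\theta$. An element $s\in G\theta$ of finite order can be conjugated so that $\operatorname{Ad}s$ commutes with $\tau$. It then defines a real reductive group
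$$G_s=\{x\in G:\ sxs^{-1}=\tau(x)\}.$$
When $s^2$ is central, these are the strong real forms of the inner class [ABV].

Let $\mathfrak g_\zeta$ be the $\zeta$-eigenspace of $\operatorname{Ad}s$. For non-real $\zeta$, the group $G_s$ preserves a Hermitian form on $\mathfrak g_\zeta\oplus\mathfrak g_{-\zeta}$. We call a representation in $G_s$ *maximal* if, whenever $\operatorname{Im}\zeta<0$, this form has signature $(p,p)$ and the subbundle corresponding to $\mathfrak g_\zeta$ has the maximal degree $p(g-1)$. The condition is empty when $s^2$ is central.

Let $\mathcal C(G,\theta)$ be the set of components of maximal representations in all the spaces $\mathcal M_{G_s}$, modulo conjugation and the following identification, called *rotation*. If a representation commutes with a circle $\lambda$ centralized by $s$, it takes values in $G_{s_t}$ for $s_t=\lambda(e^{2\pi it})s$. If it is maximal for all rational $t\in[0,t_0]$, we identify its components at $t=0$ and $t=t_0$. For instance, rotation identifies the two extremal components of $\mathcal M_{\mathrm{PU}(2,1)}$. We shall see that it has no effect on a component containing a representation that is irreducible in $G$.

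**Theorem B.** *Let $\theta^\vee$ be the pinned automorphism of $G^\vee$ dual to $\theta$. There are a finite set $\mathcal W$ and, for each $w\in\mathcal W$, a group $\Gamma_w$ acting on finite abelian groups $\Pi_w(G)$ and $\Pi_w(G^\vee)$, with the following properties.*

1. *There are bijections*
$$\mathcal C(G,\theta)\cong\coprod_{w\in\mathcal W}\Pi_w(G)/\Gamma_w,\qquad \mathcal C(G^\vee,\theta^\vee)\cong\coprod_{w\in\mathcal W}\Pi_w(G^\vee)/\Gamma_w .$$
2. *There is a perfect $\Gamma_w$-invariant pairing $\Pi_w(G)\times\Pi_w(G^\vee)\to\mathbb Q/\mathbb Z$.*
3. *All components indexed by $w$, for either group, have the same closed image $B(w)$ in the Hitchin base.*

*In particular, the Fourier transform is an isomorphism $\mathbb C[\mathcal C(G,\theta)]\cong\mathbb C[\mathcal C(G^\vee,\theta^\vee)]$, and the two packets indexed by $w$ have the same size.*

The groups with $s^2$ non-central play the role of endoscopic groups. For example, the $2^{2g+1}$ components for $\mathrm{SO}(1,4)$ are balanced by the two elements $s=\operatorname{diag}(i,-i)\oplus(\pm 1)$ of $\mathrm{Sp}(4,\mathbb C)$. Each gives $G_s=\mathrm{SL}(2,\mathbb R)\times\mathrm{SU}(2)$, with $2^{2g}$ maximal components.

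Theorem B is an analogue for real groups, at the level of components, of the topological mirror symmetry of Hausel and Thaddeus [HT]. The idea of comparing dual Hitchin systems over a local field is due to Groechenig, Wyss and Ziegler [GWZ]; see also [LW]. The relation between twisted arcs and fixed loci comes from the McKay correspondence [DL]. Schaposnik [Sc] identified the split real points of a smooth Hitchin fibre with its points of order two, and their monodromy was used to count components in rank two in [BS]. For real structures induced by an involution of $\Sigma$, the components for dual groups were compared in [BGH].

The main difficulty here is that the moduli spaces of a closed surface are singular, and whole real components can lie in the singular locus. Our method uses the symplectic form to control the singularities. We consider points over a Laurent series field at which this form vanishes to the least possible order. We show that the automorphism groups of their reductions have tori as identity components, and deduce that the points correspond to the elements of $\mathcal C(G,\theta)$. The same points can then be counted using Néron models of Hitchin fibres.

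The paper is organized as follows. Section 2 recalls the facts about Higgs bundles that we use. Section 3 contains the dimension estimates. Section 4 relates components to points over Laurent series, and Section 5 proves the theorems.

## 2. Higgs bundles and real groups

### 2.1 Higgs bundles

Put $n=(g-1)\dim G$ and let $K$ be the canonical bundle. Fix a non-degenerate symmetric form on $\mathfrak g$ invariant under $\widehat G$.

Let $R$ be Simpson's scheme of semistable $G$-Higgs bundles, of all topological types, framed at a point of $\Sigma$ [Si, §9]. The action of $G$ has a quasi-projective good quotient $M$. Its closed orbits are the polystable bundles and its stabilizers are the automorphism groups. The Hitchin map $h\colon M\to A\cong\mathbb C^n$ is proper [Fa, Si].

For $z=(E,\Phi)$, put
$$C(z)=[\operatorname{ad}E\xrightarrow{\operatorname{ad}\Phi}\operatorname{ad}E\otimes K],\qquad \mathfrak a(z)=\mathbb H^0(C(z)),\qquad V(z)=\mathbb H^1(C(z)).$$
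These are the infinitesimal automorphisms and deformations. Serre duality gives $\mathbb H^2=\mathfrak a^*$ and a symplectic form $\omega$ on $V$, and
$$\dim V=2n+2\dim\mathfrak a.\tag{2.1}$$
The Higgs bundle $(\operatorname{ad}E,\operatorname{ad}\Phi)$ is semistable. Hence a direct summand of rank $r$ has degree zero and contributes at least $(2g-2)r$ to $\dim V$.

We use the following facts about the stack $\mathcal H$ of all $G$-Higgs bundles.

**(F1)** The map $h\colon\mathcal H\to A$ is flat of relative dimension $n$ [Fa, Gi].

**(F2)** The Picard stack $\mathcal P\to A$ of torsors under the regular centralizer acts on $\mathcal H$. The everywhere regular Higgs bundles form a $\mathcal P$-torsor, trivialized by the Hitchin section. The gradients of the invariant polynomials identify $\operatorname{Lie}\mathcal P$ with $T^*A$, acting by Hamiltonian vector fields [Ng, §4].

**(F3)** Let $A^\circ\subset A$ be the dense open set where the discriminant has simple zeros. Over $A^\circ$ all Higgs bundles are regular and stable, with automorphism group $Z(G)$. The coarse space of a fibre of $\mathcal P$ there is an extension of a finite group by an abelian variety [DP].

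**(F4)** An invariant form identifies the Hitchin bases of $G$ and $G^\vee$. Over $A^\circ$ there is a canonical isomorphism $\mathcal P_{G^\vee}\cong\mathcal P_G^D:=\operatorname{Hom}(\mathcal P_G,B\mathbb G_m)$ [DP, CZ]. It is constructed from the root datum and the cameral cover, so it commutes with pinned automorphisms.

**(F5)** If the discriminant of $a\in A$ is not identically zero, the everywhere regular bundles are dense in $h^{-1}(a)$. This follows from the density of the regular locus in affine Springer fibres [Ng, §4.16]. That local statement does not involve the twisting line bundle, and passes to characteristic zero by spreading out.

### 2.2 Real groups

Let $\theta\in\widehat G$ act on $R$ by $(E,\Phi)\mapsto(\theta E,-\theta\Phi)$. This changes the sign of $\omega$. From now on $s$ denotes an element of $G\theta$ of finite order, and $G^s$ its centralizer in $G$.

The fixed scheme $R^s$ parametrizes framed semistable pairs consisting of a $G^s$-bundle $E$ and a section $\Phi$ of $E(\mathfrak g_{-1})\otimes K$. A $G^s$-orbit in $R^s$ is closed exactly when its $G$-orbit is closed [Lu2]. Non-abelian Hodge theory [GGM1] gives a homeomorphism $\mathcal M_{G_s}\cong R^s/\!/G^s$. Thus the components of $\mathcal M_{G_s}$ are the components of $R^s$ modulo $G^s$.

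For $z\in R^s$, write $E_\zeta=E(\mathfrak g_\zeta)$. The complex $C(z)$ is the sum of the eigencomplexes
$$C_\zeta=[E_\zeta\to E_{-\zeta}\otimes K],$$
and $C_\zeta$ is Serre dual to $C_{-\bar\zeta}$. We obtain eigenspaces $\mathfrak a_\zeta$ and $V_\zeta$. Let $V^+$ and $V^-$ be the sums of the $V_\zeta$ with $\operatorname{Im}\zeta>0$ and $\operatorname{Im}\zeta<0$. Then (2.1) reads
$$n=\dim V_1+\tfrac12\dim V^++\tfrac12\dim V^--\dim\mathfrak a.\tag{2.2}$$
Deformations within $R^s$ are governed by $C_1$, with obstructions in $\mathbb H^2(C_1)=\mathfrak a_{-1}^*$.

We also use points $z\in R^s(k)$, where $k$ is algebraically closed of finite transcendence degree over $\mathbb C$. Such a point has a Kodaira–Spencer map
$$\kappa_z\colon\operatorname{Der}_{\mathbb C}(k)\to V_1(z).$$
Its rank $m(z)$ is unchanged by the action of $G^s(k)$. Every element of $\mathfrak a(z)$ extends to the first order deformation defined by a derivation, so
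$$\mathfrak a(z)\cdot\operatorname{im}\kappa_z=0.\tag{2.3}$$
We call $z$ *general* if $R^s$ is smooth at $z$ and $\kappa_z$ is surjective. For a smooth point, this means that the $(G^s)^\circ$-orbit of the Zariski closure of $z$ is dense in an irreducible component of $R^s$.

### 2.3 Milnor–Wood inequalities

Call $(s,z)$ *maximal* if $\operatorname{ad}\Phi\colon E_\zeta\to E_{-\zeta}\otimes K$ is an isomorphism whenever $\operatorname{Im}\zeta<0$.

**Lemma 2.1.** *The pair $(s,z)$ is maximal if and only if $\chi(C_\zeta)=0$ for all $\zeta$ with $\operatorname{Im}\zeta<0$. In particular, maximality is constant on connected components of $R^s$.*

*Proof.* We follow [Go, §3]. The summand $E_\zeta\oplus E_{-\zeta}$ is semistable of degree zero. Let $p$ and $q$ be the two ranks, let $d=\deg E_\zeta$, and let $r$ be the generic rank of the map. Let $U'$ be its kernel and $U\otimes K$ its saturated image.

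Semistability gives $\deg U'\le0$ and $d+\deg U\le0$, while $d-\deg U'\le\deg U+(2g-2)r$. Hence $d\le(g-1)r$, and
$$-\chi(C_\zeta)=(g-1)(p+q)-2d\ \ge\ (g-1)(p+q-2r)\ \ge\ 0.$$
If $\chi(C_\zeta)=0$, then $p=q=r$ and $d=p(g-1)$. The determinant of the map is then a non-zero section of a line bundle of degree zero, so the map is an isomorphism. The converse is clear. ∎

Suppose that a cocharacter $\lambda$ of $G^s$ fixes $z\in R^s$, and put $s_t=\lambda(e^{2\pi it})s$. If $(s_t,z)$ is maximal for all rational $t\in[0,t_0]$, we say that the components of $z$ in $R^s$ and $R^{s_{t_0}}$ differ by a *rotation*. We may always take $z$ to be a polystable complex point, by specializing and passing to a closed orbit of the centralizer of $s$ and $\lambda$.

Thus $\mathcal C(G,\theta)$ is the set of pairs $(s,Y)$, with $Y$ a maximal component of $R^s$, modulo conjugation and rotation.

## 3. Dimension estimates

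Let $z_0\in R^s(k)$ be polystable, and let $\lambda$ be a cocharacter of its stabilizer in $G^s$. In the next two lemmas, $\mathfrak a$ and $V$ refer to $z_0$, and a second subscript refers to $\lambda$-weights. The algebra $\mathfrak a$ is reductive. For a subspace $W\subset V$ stable under $s$ and $\mathfrak a$, put
$$\psi(W)=\dim(\mathfrak a\cdot W)_{1,\le0}+\tfrac12\dim W^-,\qquad \varepsilon=\psi(V)+\operatorname{rk}\mathfrak a_1-\dim\mathfrak a .$$
We call $z_0$ *tame* if $\mathfrak a$ is abelian and $\mathfrak a=\mathfrak a_1$. The next estimate is in the spirit of the null cone estimates of [HSS].

**Lemma 3.1.** *We have $\varepsilon\ge0$. If $\varepsilon=0$, then $z_0$ is tame and $V^-=0$. If $V^-=0$ and $z_0$ is not tame, then $\varepsilon\ge2$.*

*Proof.* Write $\mathfrak a=\mathfrak a'\oplus\mathfrak z$, with $\mathfrak a'$ semisimple and $\mathfrak z$ the centre. Decompose $\mathfrak z=\mathfrak z_1\oplus\mathfrak z_{-1}\oplus\mathfrak z_{nr}$, where the last summand carries the non-real eigenvalues of $s$. Then
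$$\varepsilon=\psi(V)+\operatorname{rk}\mathfrak a'_1-\dim\mathfrak a'-\dim\mathfrak z_{nr}-\dim\mathfrak z_{-1}.$$
The function $\psi$ is additive and non-negative. We evaluate it on three independent summands of $V$.

The trivial Higgs bundle $\mathfrak a\otimes\mathcal O$ is an orthogonal direct summand of $\operatorname{ad}E$. So $V$ contains $\mathfrak a\otimes H$, where $H=H^1(\mathcal O)\oplus H^0(K)$ and $s$ acts on the two $g$-dimensional summands by $+1$ and $-1$.

(a) The $\lambda$-weights on $\mathfrak a'_1$ and on $\mathfrak a'_{-1}$ are symmetric about zero. The zero weight space of $\mathfrak a'_1$ contains a Cartan subalgebra. Hence $\psi(\mathfrak a'\otimes H)\ge\frac g2(\dim\mathfrak a'+\operatorname{rk}\mathfrak a'_1)$, and
$$\psi(\mathfrak a'\otimes H)+\operatorname{rk}\mathfrak a'_1-\dim\mathfrak a'\ge2\operatorname{rk}\mathfrak a'_1 .$$
This is at least $2$ if $\mathfrak a'\ne0$, since an automorphism of a non-zero semisimple Lie algebra has non-zero fixed points.

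(b) We have $\psi(\mathfrak z\otimes H)=\frac g2\dim\mathfrak z_{nr}\ge\dim\mathfrak z_{nr}$.

(c) Suppose $\mathfrak z_{-1}\neq0$. Its centralizer in $\mathfrak g$ is a Levi subalgebra. Let $\nu\geq\dim \mathfrak z_{-1}$ be the number of positive roots outside it. The sum $W$ of the non-zero weight spaces of $\mathfrak z_{-1}$ in $V$ has dimension $4\nu(g-1)$.

A generic element of $\mathfrak z_{-1}$ gives $\lambda$-equivariant isomorphisms $W_\zeta\cong W_{-\zeta}$. Therefore $\dim W^-=\dim W^+$, and $W_1\cong W_{-1}=W_1^*$ has symmetric weights. It follows that $\psi(W)\ge\frac14\dim W=\nu(g-1)$. We claim that
$$\psi(W)\ge\dim\mathfrak z_{-1}+2 .$$

For $g\ge3$ this is clear unless $\nu=1$. In that case $\mathfrak z_{-1}$ is a Cartan subalgebra of a factor $\mathfrak{sl}_2$, on which $s$ is an involution and $\lambda$ acts trivially. Then $\psi(W)=\frac12\dim W\ge4$.

For $g=2$, assumption $(*)$ implies that each simple root occurs in at least two non-simple positive roots. Hence $\nu\ge\dim\mathfrak z_{-1}+2$, and the claim follows.

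Adding (a), (b) and (c) gives $\varepsilon\ge0$, with $\varepsilon\ge2$ if $\mathfrak a'\neq0$ or $\mathfrak z_{-1}\ne0$.

Suppose next that $\mathfrak a=\mathfrak z_1\oplus\mathfrak z_{nr}$ with $\mathfrak z_{nr}\ne0$. Then $s$ permutes the non-zero weights of $\mathfrak z$ on $\mathfrak g$ with a cycle of some length $l\ge3$. On the corresponding non-zero summand of $V$, the set of eigenvalues of $s$ is stable under multiplication by $l$-th roots of unity. It therefore meets the lower half plane, so $V^-\neq0$ and $\varepsilon>0$.

In the remaining case $z_0$ is tame, and $\varepsilon=\psi(V)\ge\frac12\dim V^-$. ∎

Now let $z\in R^s(k)$ be arbitrary. After conjugating by $G^s(k)$, there is a cocharacter $\lambda$ of $G^s$, defined over $\mathbb C$, such that $z_0=\lim_{u\to0}\lambda(u)z$ is polystable. We call $z$ *tame* if $z_0$ is. Let $r(z)$ be the dimension of a maximal torus in the stabilizer of $z$ in $G^s$.

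**Lemma 3.2.** *We have*
$$m(z)-r(z)+\tfrac12\dim V^+(z_0)\le n-\varepsilon .$$
*If $z$ is tame, the identity component of its stabilizer in $G$ is a torus contained in $G^s$, and $R^s$ is smooth at $z$.*

*Proof.* The bundle $z$ has a reduction to the parabolic subgroup of $\lambda$, with Levi quotient $z_0$. Thus $C_1(z)$ is filtered by $\lambda$-weights, with graded complex $C_1(z_0)$.

The map $\kappa_z$ lifts to $\mathbb H^1(C_1^{\ge0}(z))$. Its projection to $V_{1,0}$ is $\kappa_{z_0}$, whose image lies in $V_1^{\mathfrak a}$ by (2.3). Consider the exact sequence
$$\mathbb H^0(C_1^{\ge0}(z))\to\mathfrak a_{1,0}\xrightarrow{\ \delta\ }\mathbb H^1(C_1^{>0}(z))\to\mathbb H^1(C_1^{\ge0}(z))\to V_{1,0}.$$
The third term has dimension at most $\dim V_{1,>0}$.

The kernel of $\delta$ is the Lie algebra of a quotient of a subgroup of the stabilizer of $z$ in $G^s$. It therefore meets a Cartan subalgebra of $\mathfrak a_{1,0}$ in dimension at most $r(z)$. So $\operatorname{rk}\delta\ge\operatorname{rk}\mathfrak a_1-r(z)$, and
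$$m(z)\le\dim V_1^{\mathfrak a}+\dim V_{1,>0}-\operatorname{rk}\mathfrak a_1+r(z).$$
By (2.2), this is the stated inequality.

If $z_0$ is tame, then $\mathfrak a=\mathfrak a_{1,0}$. The filtration shows that $\mathfrak a(z)=\mathbb H^0(C_1^{\ge0}(z))$ and that this space injects into $\mathfrak a$. So the identity component of the stabilizer lies in $G^s$ and maps with finite kernel to a torus. Smoothness follows from $\mathfrak a_{-1}(z)=0$. ∎

**Proposition 3.3.** *Every maximal connected component $Y$ of $R^s$ is normal, hence irreducible. Its generic point is tame.*

*Proof.* At a polystable point $z_0$ of $Y$ we have $V^-=0$, and $\mathfrak a_\zeta=0$ for $\operatorname{Im}\zeta<0$. The Killing form pairs $\mathfrak a_\zeta$ with $\mathfrak a_{\bar\zeta}$, so $\mathfrak a=\mathfrak a_1\oplus\mathfrak a_{-1}$. Then (2.2) gives $n-\frac12\dim V^+(z_0)=-\chi(C_1)$.

Let $Z\subset Y$ be irreducible and stable under $(G^s)^\circ$, with geometric generic point $z$. Then $m(z)=\dim Z-\dim G^s+\dim\mathfrak a_1(z)$. Lemma 3.2 gives
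$$\dim Z\le e-\varepsilon,\qquad e:=\dim G^s-\chi(C_1).$$
By Lemma 3.1, $\dim Z\le e-2$ unless $z$ is tame.

By deformation theory, $Y$ is formally locally defined by $h^2(C_1)$ equations in a smooth space of dimension $e+h^2(C_1)$. Hence $Y$ is a local complete intersection of pure dimension $e$, with tame generic points, and is smooth in codimension one. Serre's criterion applies. ∎

**Lemma 3.4.** *Let $(s,z)$ be maximal, tame and general. Let $\lambda$ be a cocharacter of $G^s$, defined over $\mathbb C$, such that $z'=\lim_{u\to 0}\lambda(u)z$ exists. Then $(s_t,z')$ is maximal and general for small rational $t>0$.*

*Proof.* The point $z'$ is tame, so $\mathfrak a(z')$ is fixed by $s$ and $\lambda$. Thus $\mathbb H^2$ vanishes on all graded pieces of $C_1(z)$, and $\mathbb H^0$ vanishes on those of non-zero weight.

The surjection $\kappa_z$ factors through $\mathbb H^1(C_1^{\ge0}(z))$. By the long exact sequences, $V_{1,<0}(z')=0$ and $\kappa_{z'}$ maps onto $V_{1,0}(z')$. By duality, $V_{-1,>0}(z')=0$.

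Replacing $s$ by $s_t$ replaces $V_1$ by $V_{1,0}$, and $V^-$ by $V^-\oplus V_{1,<0}\oplus V_{-1,>0}=0$. Lemma 2.1 finishes the proof. ∎

Call a maximal component *free* if its generic point has finite stabilizer in $G$.

**Lemma 3.5.** *Every class in $\mathcal C(G,\theta)$ contains a free component.*

*Proof.* Choose $(s,Y)$ in the class so that the generic value of $\dim\mathfrak a$ is minimal, and suppose that this value is positive. Take a complex point $z$ in a suitable dense open subset of $Y$. By Proposition 3.3, the identity component of its stabilizer is a torus in $G^s$. Let $\lambda$ be a non-trivial cocharacter of this torus. It acts non-trivially on $V(z)$.

The pair $(s_t,z)$ stays maximal as long as the eigenvalues of $s_t$ on $V(z)$ stay in the closed upper half plane. Let $t_1\ge0$ be the time at which an eigenvalue is first about to leave it. Then $\lambda$ acts non-trivially on a real eigenspace of $s_{t_1}$, and so by duality on $V_1$.

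The scheme $R^{s_{t_1}}$ is smooth at $z$. If $\dim\mathfrak a$ were constant near $z$ on it, then $\mathfrak a(z)$ would annihilate $V_1$. So its generic value there is smaller, a contradiction. ∎

Let $T$ be the maximal torus of the pinning and $T_0=(T^\theta)^\circ$. Every $s$ is conjugate to $e^{2\pi ix}\theta$ with $x\in X_*(T_0)_{\mathbb Q}$, and $T_0$ is then a maximal torus of $G^s$. Only finitely many subschemes $R^s$ occur for such $s$. One that contains a free component determines $s$ up to finitely many choices. Hence $\mathcal C(G,\theta)$ is finite.

## 4. Symplectic points

### 4.1 Points over Laurent series

Let $k$ be an algebraic closure of $\mathbb C(t_1,\dots,t_{2n})$. Put $O=k[[\varpi]]$ and $F=k((\varpi))$. Let $\bar F$ be the field of Puiseux series, with valuation ring $\bar O$ and automorphism $\gamma(\varpi^a)=e^{2\pi ia}\varpi^a$.

Let $\mathbb G$ be the group of $\mathbb C[[\varpi]]$-automorphisms of $O$. It acts on $\bar F$, fixing each $\varpi^a$. The $\mathbb C[[\varpi]]$-derivations of $O$ form a free $O$-module $D$ of rank $2n$, with $D/\varpi D=\operatorname{Der}_{\mathbb C}(k)$.

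We shall use the following consequence of Hensel's lemma.

**(T)** Let $k_0\subset k$ be an algebraically closed field containing $\mathbb C$. Let $X$ be smooth over $k_0[[\varpi]]$, with irreducible special fibre of dimension $\operatorname{trdeg}(k/k_0)$. Then the points of $X(O)$ which reduce to the generic point form one orbit of $\operatorname{Aut}(O/k_0[[\varpi]])$.

Indeed, each such point identifies $O$ with the completed strict henselization of $X$ at that generic point.

Call $p\in R(\bar F)$ *admissible* if
$$\gamma p=\theta p\qquad\text{and}\qquad h(p)\in A^\circ(\bar F)\cap A(\bar O).$$
Applying $\omega$ to Kodaira–Spencer classes gives an alternating form $\omega_p$ on $D$. Since $\theta^*\omega=-\omega$, it takes values in $\varpi^{1/2}F$.

**Definition 4.1.** An admissible point $p$ is *symplectic* if $\varpi^{-1/2}\omega_p$ is a perfect $O$-valued form on $D$. We write $\mathcal S(G,\theta)$ for the set of symplectic points modulo $\mathbb G$ and the twisted loop group $L=\{x\in G(\bar F):\gamma x=\theta x\theta^{-1}\}$.

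A *model* of an admissible point $p$ is a pair $(s,q)$, where $q=xp\in R(\bar O)$ for some $x\in G(\bar F)$ with $\gamma(x)\theta x^{-1}=s$. Then $\gamma q=sq$, so the *reduction* $z$ of $q$ lies in $R^s(k)$. Models can be changed in three ways:

* by conjugating with an element of $G(\mathbb C)$;
* by replacing $q$ with $uq$, where $u\in G(\bar O)$ and $\gamma u=sus^{-1}$, for example $u\in G^s(k)$;
* by passing to $(e^{2\pi iy}s,\varpi^yq)$, where $y$ is a rational cocharacter of $G^s$ defined over $\mathbb C$ and $\varpi^yq$ is integral.

**Lemma 4.2.** *Every admissible point has a model whose reduction satisfies $r(z)=0$.*

*Proof.* Since $h$ is proper, the image of $p$ in $M$ is integral. It lies in a $\theta$-stable affine open set. Embed the preimage of this set in $R$ as a closed subscheme of a representation of $\widehat G$. By semistable reduction [AHH, Theorem A.8], some translate of $p$ is integral over $F_l=F(\varpi^{1/l})$, for a suitable even $l$.

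Points of the Bruhat–Tits building of $G(F_l)$ define norms on this representation. Let $\Omega$ be the set of points at which $p$ has norm at most $1$. In an apartment it is given by inequalities
$$\operatorname{val}(p_\chi)+\langle\chi,y\rangle\ge0,$$
where the $p_\chi$ are the weight components of $p$. Thus $\Omega$ is closed, convex and non-empty. It is bounded, because $p$ is stable and so its orbit map is finite.

The finite group generated by $\theta\gamma$ preserves $\Omega$, so it has a fixed point in $\Omega$. By tame descent [PY], its fixed points in the building form the building of $L$. The apartments of the latter are the $L$-translates of $X_*(T_0)_{\mathbb R}$. Let $\Omega_L\ne\emptyset$ be the part of $\Omega$ in this building.

In an apartment through the origin, $\Omega_L$ is a polytope whose vertices lie in a fixed lattice, since $\operatorname{val}(p_\chi)\in\frac12\mathbb Z$. So $\Omega_L$ has a point at maximal distance from the origin, and this point is rational and extreme. Translating $p$ by $L$, we write it as $x\in X_*(T_0)_{\mathbb Q}$. Then $(s,q)=(e^{2\pi ix}\theta,\varpi^xp)$ is a model.

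Suppose that a non-trivial cocharacter $\lambda$ of $G^s$ fixes its reduction. Conjugating by $(G^s)^\circ(k)$, we may take $\lambda$ in $T_0$. Then $x\pm t\lambda\in\Omega_L$ for small $t$, which contradicts extremality. ∎

**Lemma 4.3.** *For an admissible point $p$, the form $\omega_p$ takes values in $\varpi^{1/2}O$. If $p$ is symplectic, the reduction of every model satisfies*
$$n\le m(z)+\tfrac12\dim V^+(z).\tag{4.1}$$

*Proof.* Let $(s,q)$ be a model, defined over $O_l=k[[\varpi^{1/l}]]$ with $s^l=1$. Let $\mathbb V$ be the first hypercohomology of $C(q)$ over $O_l$. The Kodaira–Spencer classes of elements of $D$ lie in $\mathbb V$, on which $\omega$ is $O_l$-valued. This proves the first assertion.

These classes are fixed by the semilinear automorphism $s^{-1}\gamma$ of $\mathbb V$. Moreover $\mathbb V\otimes k$ injects into $V(z)$. Choose generators $e_j$ of $\mathbb V$ lifting a basis of $\mathbb V\otimes k$, such that $\varpi^{a_j}e_j$ is invariant for some $a_j\in[0,1)$. Then $\bar e_j\in V_{\exp(2\pi ia_j)}$, and the class of $\partial\in D$ has the form
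$$\sum_j f_j(\partial)\,\varpi^{a_j}e_j,\qquad f_j\in\operatorname{Hom}_O(D,O).$$

Fix a Lagrangian subspace of $V_{\sqrt{-1}}$. Define $I\subset D/\varpi D$ by two conditions: $\bar f_j=0$ for $a_j<\frac14$, and $\sum_{a_j=1/4}\bar f_j\bar e_j$ lies in that Lagrangian. On lifts of elements of $I$, the form $\omega_p$ has valuation greater than $\frac12$. So $I$ is isotropic, and has codimension at least $n$.

The conditions with $a_j=0$ have rank $m(z)$. The others number at most $\frac12\dim V^+$, because $\omega$ pairs the exponents $a$ and $\frac12-a$. ∎

### 4.2 Reductions of symplectic points

**Proposition 4.4.** *Let $p$ be symplectic. The reduction of every model of $p$ is maximal and general. The components containing these reductions form exactly one class in $\mathcal C(G,\theta)$.*

*Proof.* *Step 1: models with $r(z)=0$.* For such a model, (4.1), semicontinuity and Lemma 3.2 give
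$$n\le m(z)+\tfrac12\dim V^+(z)\le m(z)+\tfrac12\dim V^+(z_0)\le n-\varepsilon.$$
So $\varepsilon=0$. By Lemmas 3.1 and 2.1, $z$ is tame and maximal. Since $r(z)=0$, its stabilizer is finite. Then (2.2) gives $m(z)=\dim V_1(z)$, so $z$ is general.

*Step 2: the models form a polytope.* By Lemma 4.2 there is a model $(s,q)$ as in Step 1. Let $H$ be the stabilizer of $z_0$ in $G$. Its identity component is a torus $S\subset G^s$, which after conjugation we may take to be defined over $\mathbb C$.

Apply Luna's slice theorem [Lu1] to $\widehat G$ at $z_0$. We obtain an affine slice $N$, stable under $H$ and $s$, such that $G\times^HN\to R$ is the pullback of an étale map of quotients. Therefore $q$ lifts to a point $\tilde q\in(G\times^HN)(\bar O)$ with $\gamma\tilde q=s\tilde q$.

Since $z$ flows to $z_0$ under a cocharacter of $G^s$, the image of $\tilde q$ in $G/H$ reduces to a point in the component of $(G/H)^s$ through the base point. That component is an orbit of $(G^s)^\circ$. The map $G\to G/H$ is smooth, so by Hensel's lemma and averaging the image lifts to some $u\in G(\bar O)$ with $\gamma u=sus^{-1}$. Replacing $q$ by $u^{-1}q$, we may assume that $q\in N(\bar O)$.

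Suppose that $xq$ is integral for some $x\in G(\bar F)$. It has the same image in the quotient as $q$, so $[x,q]$ is an integral point of $G\times^HN$. Hence $x\in G(\bar O)\varpi^y$ for some $y\in X_*(S)_{\mathbb Q}$. Up to conjugation, the reductions of all models of $p$ are therefore the reductions $(s_y,z_y)$ of the models
$$(e^{2\pi iy}s,\ \varpi^yq),\qquad y\in\Delta\cap X_*(S)_{\mathbb Q}.$$
Here $\Delta\subset X_*(S)_{\mathbb R}$ is defined by the inequalities $\operatorname{val}(q_\chi)+\langle\chi,y\rangle\ge0$, for a linear embedding of $N$. It is a rational polytope, bounded because $p$ is stable.

The point $z_y$ is constant on the relative interior of each face of $\Delta$. The identity component of its stabilizer is the subtorus of $S$ parallel to that face. In particular, Step 1 applies at the vertices.

*Step 3: all reductions are maximal and general.* By Lemma 3.4 this holds near the vertices. The eigenvalues of $s_y$ on $\mathfrak g$ have the form $e^{2\pi if(y)}$, with $f$ affine. We claim that, on the relative interior of a face, no non-constant $f$ takes a value $c\in\frac12\mathbb Z$.

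Suppose that this happens at $y$, on a face of minimal dimension. Then $\mathfrak a(z_y)$ has a pair of opposite non-zero weights on $E_1\oplus E_{-1}$. They contribute at least $2(2g-2)$ to the dimension of $V_1\oplus V_{-1}$, and by duality half of this lies in $V_1$. By (2.3),
$$m(z_y)\le\dim V_1(z_y)-(2g-2).\tag{4.2}$$
Combining this with (4.1) and (2.2) gives $\dim\mathfrak a(z_y)\ge2g-2\geq 2$. So the face is not an edge.

By minimality, the hyperplane $f=c$ crosses the interior of no edge. The vertices of its intersection with the face are therefore vertices of $\Delta$. We may then choose $y$ arbitrarily close to a vertex of $\Delta$. There $z_y$ is general, which contradicts (4.2). This proves the claim.

By the claim, on the relative interior of a face the complex $C_1$ is independent of $y$, and so is the sum of the $C_\zeta$ with $\operatorname{Im}\zeta<0$. Hence every $(s_y,z_y)$ is maximal and general.

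Now join two rational points of $\Delta$ by a segment. The reduction is constant along the open segment, is fixed by its direction, and is a limit of the reduction at either end. So the components at the two ends differ by a rotation.

*Step 4: every component in the class occurs.* Let $(s,q)$ be a model with reduction $z\in Y$. Consider a rotation given by $z'\in Y$, $\lambda$ and $t_0>0$. Let $Y'$ be the component of $z'$ in the fixed scheme $R^{s,\lambda}$.

Since $(s_t,z')$ is maximal for small $t>0$, the negative weight part of $C_1(z')$ is acyclic. So the reduction of $z'$ to the parabolic subgroup of $\lambda$ extends to all nearby points of $Y$. By Proposition 3.3, $Y$ is irreducible, so the general point $z$ has such a reduction as well. After applying an element of $G^s(k)$, the limit $z''=\lim\lambda(u)z$ exists and lies in $Y'$.

For small $t>0$, the pair $(s_t,\varpi^{t\lambda}q)$ is a model with reduction $z''$. At the first value of $t$ at which the reduction changes, we still have a model. Its reduction flows to $z''$, so it lies in the component of $z'$ in $R^{s_t}$. This reduction is not fixed by $\lambda$, so $R^{s_t}\neq R^{s,\lambda}$. That happens for only finitely many $t\in[0,t_0]$. Repeating the argument, we reach $t_0$. ∎

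If a component contains a stable point, then $S$ is trivial and $\Delta$ is a point. Together with the next theorem, this shows that the class of such a component consists of its conjugates alone.

**Theorem 4.5.** *Reduction defines a bijection $\mathcal S(G,\theta)\to\mathcal C(G,\theta)$.*

*Proof.* By Proposition 4.4 and Lemma 3.5, it suffices to fix a free component $(s,Y)$ and show that exactly one element of $\mathcal S(G,\theta)$ has a model reducing to a general point of $Y$.

Choose a complex point of $Y$ with finite stabilizer. The scheme $R$ is smooth there. Take an $s$-stable smooth transversal $N$ to the orbit, of dimension $2n$. After shrinking it, we may assume that:

* $G\times N\to R$ is étale;
* $N$ has étale coordinates $u_j$ on which $s$ acts by $e^{2\pi ia_j}$, with $a_j\in[0,\frac12]$;
* $N^s$ is irreducible and is defined by the vanishing of the $u_j$ with $a_j>0$.

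Since $\omega$ pairs the exponents $a$ and $\frac12-a$, we have $\sum a_j=n/2$.

A general point of $Y$ lies in the image of $(G^s)^\circ\times N^s$. A model with this reduction lifts to $G\times N$, and the lift is equivariant by uniqueness. So we may assume that $q\in N(\bar O)$.

The points $q\in N(\bar O)$ with $\gamma q=sq$ have coordinates $u_j=\varpi^{a_j}f_j$, with $f_j\in O$. They correspond $\mathbb G$-equivariantly to the $O$-points of $X=N^s\times\mathbb A^{2n-\dim N^s}$. On a basis $\partial_i$ of $D$, the Pfaffian of $\varpi^{-1/2}\omega_q$ has valuation
$$-\tfrac n2+\sum_j a_j+\operatorname{val}\det(\partial_if_j)=\operatorname{val}\det(\partial_if_j).$$
This vanishes exactly when the point of $X(O)$ reduces to the generic point.

In that case $q$ is dense in $N$, so $h(q)\in A^\circ$ by (F1). Writing $s=e^{2\pi ix}\theta$, we obtain a symplectic point $\varpi^{-x}q$. By (T), these points $q$ form one $\mathbb G$-orbit. Finally, two points with a common model differ by an element of $L$. ∎

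## 5. Connected components

### 5.1 Component groups

Let $\mathcal P$ be a Picard stack over $F$ of the kind described in (F3). Let $Z$ be its automorphism group, $P$ its coarse space, and $\mathcal N$ the identity component of the Néron model of $P^\circ$. Write $|\mathcal P(F)|$ for the group of isomorphism classes of objects.

Since $H^2(F,Z)=0$, this group is an extension of $P(F)$ by the finite group $H^1(F,Z)$. Put $d=|Z|$. Multiplying any lift by $d$ defines a homomorphism $j\colon P(F)\to|\mathcal P(F)|$. The group $\mathcal N(O)$ is divisible and has finite index in $P(F)$. Hence $j(\mathcal N(O))$ is a divisible subgroup of finite index, and we put
$$\Pi(\mathcal P)=|\mathcal P(F)|\,/\,j(\mathcal N(O)).$$
The following lemma extends Grothendieck's duality for component groups of Néron models.

**Lemma 5.1.** *The groups $\Pi(\mathcal P)$ and $\Pi(\mathcal P^D)$ are canonically Pontryagin dual. They are unchanged by extension of the algebraically closed residue field.*

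*Proof.* Regard $\mathcal P$ as a complex in degrees $-1$ and $0$. Let $\mathbb T_l$ be the homotopy fibre of multiplication by $l$, and put $\mathbb T=R\varprojlim\mathbb T_l$. There are exact sequences of finite groups
$$0\to|\mathcal P(F)|/l\to H^1(F,\mathbb T_l)\to H^1(F,\mathcal P)[l]\to0 .$$
In the limit, the first term becomes $\Pi(\mathcal P)$ and the last becomes torsion free. Thus $\Pi(\mathcal P)=H^1(F,\mathbb T)_{\rm tors}$. This proves the second assertion.

The duality pairing identifies $\mathbb T(\mathcal P^D)$ with $R\operatorname{Hom}(\mathbb T,\widehat{\mathbb Z}(1))$. By dévissage, this follows from the Weil pairing for $P^\circ$ and Cartier duality for the two finite groups.

The Galois group of $F$ is $\widehat{\mathbb Z}(1)$, and its cohomology is computed by the two-term complex $\gamma-1$. Hence
$$R\Gamma(F,\mathbb T(\mathcal P^D))=R\operatorname{Hom}(R\Gamma(F,\mathbb T),\widehat{\mathbb Z})[-1].$$
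The torsion in degree one on the right is $\operatorname{Ext}^1(H^1(F,\mathbb T),\widehat{\mathbb Z})$, which is the Pontryagin dual of $\Pi(\mathcal P)$. ∎

### 5.2 Components for an inner class

*Proof of Theorem B.* Let $F_0=\mathbb C((\varpi))$. Twist $\mathcal H\to A$ along $F_0(\varpi^{1/2})/F_0$ by the involution $(E,\Phi)\mapsto(\theta E,-\theta\Phi)$. The form $\eta=\varpi^{-1/2}\omega$ descends to the twist. By Steinberg's theorem, connected reductive groups have no non-trivial torsors over $F$. So the isomorphism classes of semistable $F$-points of the twist are the $L$-orbits of points with $\gamma p=\theta p$.

Multiplying Higgs fields by $\varpi^{1/2}$ identifies this twist with the twist by the pinned automorphism alone. The pinned automorphism preserves the Hitchin section. Let $\mathcal K$ be the function field of the twisted base. By (F2)–(F4), the generic fibres for $G$ and $G^\vee$ are dual Picard stacks over $\mathcal K$.

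A *place* is a valuation $w$ of $\mathcal K$ extending that of $F_0$, such that:

* its value group is $\mathbb Z$;
* its residue field has transcendence degree $n$ over $\mathbb C$;
* the coordinates of $A$, which lie in $\mathcal K(\varpi^{1/2})$, are integral.

Let $B(w)\subset A$ be the closure of the centre of $w$. Let $F_w$ be the completed maximal unramified extension of $\mathcal K$ at $w$, and $\Gamma_w$ the absolute Galois group of the residue field. Define $\Pi_w(G)=\Pi(\mathcal P_G\otimes F_w)$. Lemma 5.1 gives assertion (2) for every place.

On the generic fibre $P$, write $\eta^n=h^*\alpha\wedge\beta$, with $\alpha\in\Lambda^n\Omega_{\mathcal K/F_0}$. By (F2), the relative volume form $\beta$ is translation invariant. Put
$$e(w)=\operatorname{ord}_w\alpha+\operatorname{ord}_w\beta .$$
The first order is measured against the differentials of lifts of a residual transcendence basis, and the second against a Néron differential.

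*The number $e(w)$ is the same for $G$ and $G^\vee$.* Use the Killing form of $\mathfrak g$ to identify the two Cartan algebras, and transport it to $\mathfrak g^\vee$. A multiple of this identification is the differential of an isogeny $T\to T^\vee$, equivariant for $\theta$ and the Weyl group. This induces a quasi-isogeny $P_G^\circ\to P_{G^\vee}^\circ$ over $\mathcal K$ (compare [Ng, §4.18]).

Both Lie algebras are identified with $T^*A$ by the gradients of the same invariant polynomials. So the quasi-isogeny matches the two forms $\beta$ up to a non-zero complex constant. In residue characteristic zero, an isogeny induces an isomorphism on the Lie algebras of Néron models. This proves the statement, and we define
$$\mathcal W=\{w:e(w)=0\}.$$

*Symplectic points lie over places.* By the proof of Theorem 4.5, a symplectic point embeds the function field of a component of $P$ in $F$, with residual transcendence degree $2n$. Residual transcendence degree is bounded by transcendence degree, both for $\mathcal K/F_0$ and for the fibre. So the induced valuation of $\mathcal K$ has residual transcendence degree $n$, and is a place.

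Conversely, a place $w$ is induced by a continuous embedding $F_w\subset F$, and the embedding is unique up to $\mathbb G$. Fix one. The stabilizer in $\mathbb G$ of the resulting point of the base is an extension of $\Gamma_w$ by $\operatorname{Aut}(F/F_w)$. The $F$-points of the fibre are admissible.

*The symplectic points over $w$.* Néron models commute with the extension $F/F_w$ [BLR, §7.2]. By Lemma 5.1, each class in $\Pi_w(G)$ consists of the points
$$p=p_0+j(y),\qquad y\in\mathcal N(O),$$
for some $p_0\in\mathcal P(F_w)$. Choose a basis of $D$ whose first $n$ elements annihilate $F_w$. Since $\beta$ is translation invariant, the Pfaffian of $\eta_p$ has valuation
$$e(w)+\operatorname{val}\beta_0(\partial_1y,\dots,\partial_ny),$$
where $\beta_0$ is a Néron differential. The second term is non-negative, and vanishes exactly when $y$ reduces to the generic point of the special fibre of $\mathcal N$.

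Taking such a $y$ and applying Lemma 4.3 shows that $e(w)\ge0$. Therefore $p$ is symplectic if and only if $w\in\mathcal W$ and $y$ reduces to the generic point. By (T), these $y$ form one orbit of $\operatorname{Aut}(F/F_w)$. We conclude that
$$\mathcal S(G,\theta)=\coprod_{w\in\mathcal W}\Pi_w(G)/\Gamma_w .$$

Theorem 4.5 now gives assertion (1) and the finiteness of $\mathcal W$. The reductions of a symplectic point are general in their components, by Proposition 4.4. So the closure of $h(Y)$ is $B(w)$, which is assertion (3). Finally, the Fourier transform identifies the $\Gamma_w$-invariant functions on a finite abelian group with those on its dual. ∎

### 5.3 Components for split groups

Let $\theta$ be the inner class of the split form. It acts on the root datum as $-w_0$, so $\theta^\vee$ is also the split class, and the induced involution of $A$ is trivial.

Let $s\in G\theta$ act on $G$ as the Cartan involution of the split form. Such an $s$ is unique up to conjugacy. Indeed it inverts a maximal torus, and for $c\in Z(G)$ we have $cs=tst^{-1}$, where $t$ lies in that torus and $t^2=c$. We have $G_s\cong G(\mathbb R)$, and all components of $R^s$ are maximal.

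**Proposition 5.2.** *Every component $Y$ of $R^s$ dominates $A$.*

*Proof.* By Proposition 3.3 and (2.3), the identity component of the generic stabilizer is a torus acting trivially on $V_1$. It then acts trivially on $V=V_1\oplus V_1^*$, so it is trivial. Let $z=(E,\Phi)$ be a complex point in a suitable dense open subset of $Y$, so that $\mathfrak a(z)=0$.

*Step 1: $\Phi$ is generically regular semisimple.* Over the function field of $\Sigma$, write $\Phi=\Phi_{ss}+\Phi_{nil}$. Let $\mathfrak l=\mathfrak z\oplus\mathfrak l'$ be the centralizer of $\Phi_{ss}$, decomposed into its centre and derived algebra. Let $U\subset E_{-1}$ be the kernel of $\operatorname{ad}\Phi$, and $U'\subset U$ the subbundle generically equal to $U\cap\mathfrak l'$. Generically $U=\mathfrak z_{-1}\oplus U'$.

The cokernel of $E_1\to E_{-1}\otimes K$, modulo torsion, is $U^*\otimes K$. So $V_1$ maps onto $H^0(U^*\otimes K)$. The generic Jordan decomposition class of $\Phi$ is constant near $z$ in $Y$. Its tangent space is $[\mathfrak g,\Phi]+\mathfrak z$, which is orthogonal to $U'$. Hence every section of $U^*\otimes K$ vanishes on $U'$. By Serre duality,
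$$H^1(U')\to H^1(U)\quad\text{is zero.}\tag{5.1}$$

The Killing form of $\mathfrak l'$ defines a symmetric form on $U$. It is regular everywhere, since sections of $U$ preserve the subbundle generated by $\mathfrak l'$. Let $Q$ be the quotient of $U$ by its kernel. Then $Q$ injects into $Q^*$, so $\deg Q\le0$.

The map $U'\to Q$ is generically surjective, hence surjective on $H^1$. By (5.1) we get $H^1(Q)=0$, and Riemann–Roch forces $Q=0$. So $U'$ lies in the kernel of the Killing form on the centralizer of $\Phi_{nil}$ in $\mathfrak l'$. This kernel consists of nilpotent elements.

A global section of $U/U'$ is a meromorphic section $y$ of $\mathfrak z_{-1}$. Locally it is the semisimple part of a holomorphic section $u$ of $U$. The characteristic polynomial of $\operatorname{ad}y$ is therefore holomorphic, hence constant. Then $\operatorname{ad}y$ is a polynomial in $\operatorname{ad}u$ with constant coefficients, so $y$ is holomorphic. Thus $y\in\mathfrak a(z)=0$.

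We have shown that $H^0(U/U')=0$. By (5.1), $H^1(U')=0$. Semistability gives $\deg U'\le0$, so $U'=0$.

It follows that $\Phi_{nil}=0$ and that the centralizer of $\Phi$ in $\mathfrak g_{-1}$ is $\mathfrak z_{-1}$. So $\mathfrak z_{-1}$ is a Cartan subspace. Since the real form is split, it is a Cartan subalgebra of $\mathfrak g$, and $\Phi$ is generically regular.

*Step 2: $Y$ contains an everywhere regular bundle.* Let $b$ be the dimension of $h(Y)$, and put $a=h(z)$. Near $z$, the fibre $Y_a$ of $[Y/(G^s)^\circ]$ over $a$ is smooth of dimension $n-b$, with tangent space in $V_1$.

Since $h$ is $\theta$-invariant, $dh$ vanishes on the Lagrangian subspace $V_{-1}$, and so has rank $b$ on $V$. By (F2), the tangent space to the $\mathcal P_a$-orbit of $z$ has dimension $b$ and lies in $V_{-1}$. Therefore $\mathcal P_a\cdot Y_a$ has dimension at least $n$.

By (F1) and (F5), it meets the regular locus. That locus is stable under $\mathcal P_a$, so $Y_a$ contains an everywhere regular bundle with finite stabilizer. At such a point $dh\colon V\to A$ is surjective, by (F2). It vanishes on $V_{-1}$, so $h|_Y$ is a submersion there. ∎

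*Proof of Theorem A.* By Proposition 5.2, each component of $\mathcal M_{G(\mathbb R)}$ has image $A$. It therefore contains stable bundles, and forms a class of $\mathcal C(G,\theta)$ by itself.

Conversely, let $(s',Y)$ be a maximal component with image $A$, and take a point of $Y$ over $A^\circ$. Its stabilizer is $Z(G)$, so $s'^2$ is central. Every invariant polynomial $f$ satisfies $f(-\operatorname{Ad}s'(X))=f(X)$. Hence the gradients $\nabla f(\Phi)$ lie in $\mathfrak g_{-1}$. At a general point of $\Sigma$ they span a Cartan subalgebra, so $s'$ defines the split form.

Thus $\pi_0(\mathcal M_{G(\mathbb R)})$ is the union of the packets with $B(w)=A$. The same holds for $G^\vee$, and Theorem B applies. ∎

### 5.4 Components of $\mathcal M_{\mathrm{Sp}(2r,\mathbb R)}$

Let $\mathcal M_d\subset\mathcal M_{\mathrm{Sp}(2r,\mathbb R)}$ be the subspace with Toledo invariant $d$, where $|d|\le r(g-1)$. For $r=2$, the connectedness of the non-maximal $\mathcal M_d$ was expected in [Go] and proved in [GM].

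**Corollary 5.3.** *Let $g\ge2$ and $r\ge3$. Then $\mathcal M_{\mathrm{Sp}(2r,\mathbb R)}$ has $6\cdot2^{2g}+2r(g-1)-1$ connected components, and $\mathcal M_d$ is connected for $|d|<r(g-1)$.*

*Proof.* By [A+], this is the number of components of $\mathcal M_{\mathrm{SO}(r,r+1)}$. Theorem A gives the first assertion.

Each of the two maximal subspaces has $3\cdot2^{2g}$ components [GGM2]. The other $2r(g-1)-1$ subspaces are non-empty, since they contain direct sums of representations in $\mathrm{SL}(2,\mathbb R)$. So each of them is connected. ∎
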